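\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref, enumerate}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{question}{Question}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Uniform spectral gaps for affine invariant submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of Selberg's theorem for every affine invariant submanifold of a stratum of translation surfaces: the $SL_2(\R)$ actions on its congruence covers of square-free level have a uniform spectral gap. Such results were known for strata and for closed orbits. We deduce this from a transfer principle, valid for all unitary representations of the fundamental group. We also show that in genus two, one spectral gap works for all ergodic invariant measures that are not supported on closed orbits.

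The proofs combine a recurrence estimate that is uniform over the stratum, as in Dozier's work on Siegel-Veech constants, with Fourier analysis in period coordinates.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\subsection{Setting}

\paragraph{Basic definitions.} Let $\cH$ be a stratum of unit-area translation surfaces $x=(X,\omega)$ of genus $g$, and let $\widehat\cH$ be the corresponding stratum of surfaces of any area. Write $\Sigma$ for the zero set of $\omega$. Period coordinates identify $\widehat\cH$ locally with $H^1(X,\Sigma;\R)\otimes\R^2$, by
$$x=\re\omega\otimes e_1+\im\omega\otimes e_2 .$$
The group $G=SL_2(\R)$ acts linearly in these coordinates, through the factor $\R^2$. We set $g_t=\operatorname{diag}(e^t,e^{-t})$ and write $r_\theta$ for the rotation by $\theta$.

\paragraph{Invariant measures.} By Eskin-Mirzakhani \cite{em2018} and Eskin-Mirzakhani-Mohammadi \cite{emm2015}, every ergodic $G$-invariant probability measure on $\cH$ is the measure $\mu_\cM$ of an \emph{affine invariant submanifold} $\cM$, and there are countably many of these. We regard $\cM$ as a connected orbifold properly immersed in $\cH$, so that self-intersections are resolved (see \cite{sy2026}). The cone $\widehat\cM$ over $\cM$ is locally an open subset of a subspace $V\otimes\R^2$. If $d=\dim V$ and $a$ denotes area, then
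$$\lambda_\cM=\mu_\cM\otimes a^{d-1}da$$
is a Lebesgue measure in these coordinates.

Let $\Gamma_\cM$ be the orbifold fundamental group of $\cM$, divided by the central loop $\theta\mapsto r_\theta x$. Filip \cite{filip2016} proved that $\widehat\cM$ is quasi-projective, so $\Gamma_\cM$ is finitely generated. Its action on $H^1(X;\Z)$ is the \emph{monodromy} $\Gamma_\cM\to Sp_{2g}(\Z)$. The \emph{congruence cover} $\cM(q)$ is the connected cover given by the kernel of the monodromy modulo $q$. The action of $G$ lifts to it.

\paragraph{Spectral gaps.} Fix a compact neighborhood $Q$ of the identity in $G$. For a unitary representation $\pi$ of $G$, put
$$\gap(\pi)=\inf_{\|f\|=1}\ \sup_{h\in Q}\|\pi(h)f-f\| .$$
For a unitary representation $\rho$ of $\Gamma_\cM$, define $\gap(\rho)$ in the same way, using a fixed finite generating set in place of $Q$. All Hilbert spaces are separable. A family of representations has a \emph{uniform spectral gap} if these numbers are bounded away from zero. For representations of $G$, a uniform spectral gap gives constants $C,\delta>0$ such that
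$$|\langle \pi(g_t)f,f'\rangle|\le Ce^{-\delta|t|}\|f\|\,\|f'\|$$
for all $\pi$ in the family and all $SO(2)$-invariant $f,f'$ (see \cite{ratner1987}). We write $L^2_0$ for the functions of mean zero. Avila-Gou\"ezel \cite{ag2013} proved that $\gap(L^2_0(\cM))>0$ for each $\cM$.

A representation $\rho$ of $\Gamma_\cM$ defines a flat Hilbert bundle over $\cM$. The group $G$ acts on its square-integrable sections by parallel transport, and we call this representation $\pi_\rho$. For instance, if $\cM'\to\cM$ is the cover given by a finite-index subgroup $\Gamma'<\Gamma_\cM$, then
\begin{equation}
\label{eq:split}
L^2_0(\cM')=L^2_0(\cM)\oplus\pi_\rho,\qquad \rho=\ell^2_0(\Gamma_\cM/\Gamma').
\end{equation}

\subsection{Spectral gaps of covers}

Our first result says that the spectral gap of a cover is governed by the fundamental group alone.

\begin{thm}
\label{thm:transfer}
Let $\cM$ be an affine invariant submanifold, and let $\rho_1,\rho_2,\ldots$ be unitary representations of $\Gamma_\cM$. Then $\gap(\pi_{\rho_n})\to0$ if and only if $\gap(\rho_n)\to0$.
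\end{thm}

Thus the $G$ actions on a family of finite covers have a uniform spectral gap exactly when the Schreier graphs of the covers form an expander family. In Section \ref{sec:applications} we deduce the following analogue of Selberg's $3/16$ theorem.

\begin{thm}
\label{thm:selberg}
For every affine invariant submanifold $\cM$, the representations $L^2_0(\cM(q))$, with $q$ square-free, have a uniform spectral gap. If the monodromy of $\cM$ is Zariski dense in $Sp_{2g}$, the same holds with $q$ ranging over all positive integers.
\end{thm}

\begin{rmk}
The restriction on $q$ comes only from the expansion theorems that we quote. By Theorem \ref{thm:transfer}, any set of levels for which the monodromy group is known to give expanders can be used instead.
\end{rmk}

\subsection{A uniform gap in genus two}

In our second result, the submanifold itself varies inside a fixed stratum.

\begin{thm}
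\label{thm:genus2}
There is an $\epsilon>0$ such that $\gap(L^2_0(\mu))\ge\epsilon$ for every ergodic $G$-invariant probability measure $\mu$ on $\cH(2)$ or $\cH(1,1)$ that is not supported on a closed orbit.
\end{thm}

The content of the theorem is a uniform gap for the infinitely many eigenform loci in $\cH(1,1)$.

\begin{rmk}
We do not treat the closed orbits. For these, the corresponding statement would imply McMullen's expander conjecture; see Section \ref{sec:questions}. Our arguments use compactness, and we do not obtain numerical values for any of the gaps.
\end{rmk}

\subsection{Regularity result for the proofs}

Both Theorem \ref{thm:transfer} and Theorem \ref{thm:genus2} come from one proposition. It says that a section that is almost invariant under $G$ is almost parallel in \emph{all} directions tangent to $\cM$.

Fix a continuous norm on the tangent bundle of $\widehat\cH$. Extend sections from $\cM$ to $\widehat\cM$ so that they are constant along rays, and write $|\cdot|$ for the norm in the fibers. For $x\in\widehat\cM$ and a small $w\in T_x\widehat\cM$, let $x+w$ be the endpoint of the straight segment in period coordinates. Values of a section at $x$ and $x+w$ are compared by parallel transport along this segment.

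Let $K\subset\widehat\cH$ be compact and let $r>0$ be small. A \emph{coupling of size $r$ over $K$} is a measure $\tau$ on the set of pairs $(x,w)$, where $x\in\widehat\cM$ lies over $K$ and $w\in T_x\widehat\cM$ has norm at most $r$. We require that the images of $\tau$ under $(x,w)\mapsto x$ and under $(x,w)\mapsto x+w$ are both at most $\lambda_\cM$. For a section $f$, put
$$e(f;K,r)=\sup_\tau\int|f(x+w)-f(x)|^2\,d\tau(x,w),$$
where the supremum is over all such couplings.

\begin{prop}
\label{prop:main}
Let $\cM_n$ be affine invariant submanifolds of a fixed stratum $\cH$, and let $\rho_n$ be a unitary representation of $\Gamma_{\cM_n}$. Let $f_n$ be a unit vector of $\pi_{\rho_n}$, and suppose that $\sup_{h\in Q}\|hf_n-f_n\|\to0$. Then:
\begin{enumerate}[(a)]
\item The probability measures $\nu_n=|f_n|^2\mu_{\cM_n}$ on $\cH$ form a tight sequence, and every limit point is $G$-invariant.
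\item For every compact $K\subset\widehat\cH$ there is an $r>0$ such that $e(f_n;K,r)\to0$.
\end{enumerate}
\end{prop}

Part (a) adapts the main idea of Dozier \cite{dozier2019}. He used a recurrence inequality whose constants depend only on the stratum to control all invariant measures near infinity at once, and so to pass to weak-* limits. We apply the idea to measures that are only almost invariant. Part (a) lets us turn any rapid oscillation of the $f_n$ into a finite $G$-invariant measure on a bundle of covectors. We then show that no such measure exists.

\subsection{Previous work}

Selberg \cite{selberg1965} proved that the congruence covers of the modular surface have a uniform spectral gap. This is the genus one case of Theorem \ref{thm:selberg}. Brooks \cite{brooks1986} and Burger \cite{burger1986} showed that the gap of the Laplacian on a cover of a compact Riemannian manifold is controlled by the Schreier graph. Their principle does not apply directly here. The Laplacian associated with the $G$ action differentiates only along orbits, and so it gives no evident control in the transverse directions.

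Avila-Gou\"ezel-Yoccoz \cite{agy2006} proved the spectral gap for Masur-Veech measures, and Avila-Gou\"ezel \cite{ag2013} extended it to affine measures. Yoccoz proposed studying the congruence covers of strata. Magee \cite{magee2019} proved a uniform gap for these, and Magee-R\"uhr \cite{mr2019} treated covers defined by relative homology. Those proofs use Rauzy-Veech induction and information on Rauzy-Veech groups \cite{amy2018,gr2019}. For a closed orbit, which is a quotient of $G$, Theorem \ref{thm:selberg} follows from the Brooks-Burger principle and expansion. To our knowledge it was open for general $\cM$, and Theorem \ref{thm:transfer} is new even for strata. Matheus and Weitze-Schmith\"usen \cite{mws2013} gave explicit closed orbits with complementary series.

Several ideas in the proof of Proposition \ref{prop:main} are borrowed. The recurrence function is due to Eskin-Masur \cite{em2001} and Athreya \cite{athreya2006}. Ruling out an invariant measure on the frequency side is the classical route to relative property (T) for $SL_2\ltimes\R^2$; see \cite{burger1991}. DeWitt-Dolgopyat \cite{dd2025} showed that expansion of covectors gives an essential spectral gap for random diffeomorphisms of a compact manifold. The measure that records the oscillation is a version of the H-measures of Tartar \cite{tartar1990} and the defect measures of G\'erard \cite{gerard1991}. The last step is a Hopf argument.

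\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:applications} deduces Theorem \ref{thm:selberg} and some other consequences from Theorem \ref{thm:transfer}.
\item Section \ref{sec:transfer} proves Theorem \ref{thm:transfer} (Spectral gaps of covers), assuming Proposition \ref{prop:main}.
\item Section \ref{sec:genus2} proves Theorem \ref{thm:genus2} (A uniform gap in genus two), assuming Proposition \ref{prop:main}.
\item Section \ref{sec:prop} proves Proposition \ref{prop:main}.
\item Section \ref{sec:questions} lists some questions that remain open.
\end{itemize}

\section{Applications}
\label{sec:applications}

\subsection{Congruence covers}

We use two expansion theorems. Let $\Lambda<GL_N(\Z)$ be generated by a finite symmetric set, and consider the Cayley graphs of the images of $\Lambda$ modulo $q$.
\begin{itemize}
\item If the identity component of the Zariski closure of $\Lambda$ is perfect, then the graphs with $q$ square-free form an expander family (Salehi Golsefidy-Varj\'u \cite[Theorem 1]{sgv2012}).
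\item If the Zariski closure is a simple algebraic group, then the graphs with $q\ge1$ arbitrary form an expander family (He-de Saxc\'e \cite[Section 6]{hds2022}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:selberg}]
Let $\Lambda<Sp_{2g}(\Z)$ be the image of the monodromy. It is the monodromy group of an algebraic family of curves over the smooth quasi-projective orbifold $\widehat\cM$. By Deligne \cite[Section 4.2]{deligne1971}, the identity component of its Zariski closure is semisimple, hence perfect.

Let $\rho_q$ be the representation of $\Gamma_\cM$ on $\ell^2_0(\Lambda \bmod q)$. By the theorems just quoted, the $\rho_q$ have a uniform spectral gap over the stated range of $q$. By Theorem \ref{thm:transfer}, so do the $\pi_{\rho_q}$. The other summand in (\ref{eq:split}) does not depend on $q$, and it has a gap.
\end{proof}

\subsection{Other covers and bundles}

\begin{cor}
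Let $\cM'\to\cM$ be a regular cover whose deck group $\Delta$ is a quotient of $\Gamma_\cM$. Then $\gap(L^2(\cM'))>0$ if and only if $\Delta$ is not amenable.
\end{cor}

\begin{proof}
We have $L^2(\cM')=\pi_\rho$ with $\rho=\ell^2(\Delta)$, and $\gap(\rho)=0$ exactly when $\Delta$ is amenable. Apply Theorem \ref{thm:transfer} to a constant sequence.
\end{proof}

Forni-Goldman \cite{fg2018} proved mixing for lifts of the Teichm\"uller flow to bundles of character varieties. For the group $U(1)$, we obtain an exponential rate.

\begin{cor}
Let $g\ge2$, and suppose that the monodromy of $\cM$ has finite index in $Sp_{2g}(\Z)$. Let $\mathcal T\to\cM$ be the bundle with fiber $H^1(X;\R/\Z)$, with the product of $\mu_\cM$ and Haar measure. Then $\gap(L^2_0(\mathcal T))>0$.
\end{cor}

\begin{proof}
We have $L^2_0(\mathcal T)=L^2_0(\cM)\oplus\pi_\rho$, where $\rho=L^2_0(H^1(X;\R/\Z))$. The monodromy group acts ergodically on the torus and has property (T). Hence $\gap(\rho)>0$.
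\end{proof}

The hypothesis holds for all components of strata, by \cite{amy2018,gr2019}.

\section{Proof of Theorem \ref{thm:transfer} (Spectral gaps of covers)}
\label{sec:transfer}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $\widetilde\cM$ be the orbifold universal cover of $\widehat\cM$. We view sections as $\rho_n$-equivariant functions on $\widetilde\cM$ with values in the space of $\rho_n$.

Suppose that $\gap(\pi_{\rho_n})\to0$, and choose unit vectors $f_n$ as in Proposition \ref{prop:main}, with $\cM_n=\cM$. Let $B\subset\widetilde\cM$ be a sufficiently small coordinate ball. A constant multiple of Lebesgue measure on $B\times B$ defines a coupling, so part (b) gives
$$\int_B\int_B|f_n(x)-f_n(y)|^2\,dx\,dy\to0 .$$
Thus $f_n$ differs from its mean on $B$ by $o(1)$ in $L^2(B)$. The means over two overlapping balls then differ by $o(1)$. Let $v_n$ be the mean over one fixed ball $B_0$. Since $\widetilde\cM$ is connected, it follows that
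\begin{equation}
\label{eq:const}
\|f_n-v_n\|_{L^2(A)}\to0\qquad\text{for every compact }A\subset\widetilde\cM .
\end{equation}
Apply this on $B_0$ and on $\gamma B_0$, and use equivariance. We get $|\rho_n(\gamma)v_n-v_n|\to0$ for each $\gamma\in\Gamma_\cM$.

By (\ref{eq:const}), we have $\nu_n(K)-|v_n|^2\mu_\cM(K)\to0$ for each compact $K\subset\cH$. By part (a), we can choose $K$ so that $\mu_\cM(K)$ and all the $\nu_n(K)$ are as close to $1$ as we like. Hence $|v_n|\to1$, and so $\gap(\rho_n)\to0$.

Conversely, let $v_n$ be unit vectors with $|\rho_n(\gamma)v_n-v_n|\to0$ for every $\gamma$. Choose a measurable lift of $\cM$ to $\widetilde\cM$ that takes compact sets to relatively compact sets. Let $f_n$ be the section equal to $v_n$ along this lift. (If a generic point of $\cM$ has a nontrivial finite stabilizer, first average $v_n$ over that stabilizer, which changes it by $o(1)$.) For $x$ in a compact set and $h\in Q$, the values of $hf_n$ and $f_n$ at $x$ differ by $\rho_n(\gamma)$, with $\gamma$ in a finite set that does not depend on $n$. Since $\mu_\cM$ is finite, $\sup_{h\in Q}\|hf_n-f_n\|\to0$.
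\end{proof}

\begin{rmk}
Take $\rho_n$ trivial and $f_n$ of mean zero. Then (\ref{eq:const}) and tightness give both $v_n\to0$ and $|v_n|\to1$. So the argument also reproves that $\gap(L^2_0(\cM))>0$.
\end{rmk}

\section{Proof of Theorem \ref{thm:genus2} (A uniform gap in genus two)}
\label{sec:genus2}

The plan is to pass from almost invariance under $G$ to almost invariance under $SL_2(\R)\times SL_2(\R)$ on a Hilbert modular quotient, where a uniform gap is known.

We use McMullen's classification \cite{mcmullen2007}. Apart from the measures on closed orbits, the ergodic $G$-invariant probability measures in genus two are the two Masur-Veech measures and the measures $\mu_D$ on the eigenform loci $E_D\subset\cH(1,1)$. Here $D\ge4$ is a discriminant.

\paragraph{The homogeneous model.} Put $Z=Sp_4(\Z)\backslash Sp_4(\R)$. Let $L=G_1\times G_2$ be the block diagonal subgroup $SL_2(\R)\times SL_2(\R)$, acting on the right, and let $K_2=SO(2)<G_2$. The space $Z/K_2$ parametrizes principally polarized abelian surfaces with a holomorphic $1$-form of norm one. Taking Jacobians identifies $\cH(1,1)$ with an open subset of $Z/K_2$. Let $Z^\circ\subset Z$ be its preimage. We lift functions and measures on $\cH(1,1)$ to $K_2$-invariant ones on $Z^\circ$. We need the following facts; for the first two, see \cite{mcmullen2007,mcmullen2014}.

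\begin{enumerate}[(i)]
\item The preimage of $E_D$ is $Z_D\cap Z^\circ$, where $Z_D$ is a closed $L$-orbit whose stabilizer is a Hilbert modular group. When $D$ is a square, the stabilizer is a congruence subgroup of $SL_2(\mathbb Q)\times SL_2(\mathbb Q)$.

\item The $G_2$-orbits project to the leaves on which the absolute periods are constant. Suppose an $L$-orbit meets $Z^\circ$. Then its intersection with $Z\setminus Z^\circ$ is a countable union of submanifolds of real codimension at least two. These correspond to products of elliptic curves and to forms with a double zero.

\item Let $m_D$ and $m_\infty$ be the homogeneous probability measures on $Z_D$ and $Z$. Write $\mu_\infty$ for the Masur-Veech measure on $\cH(1,1)$. There is a positive continuous function $J$ on $Z^\circ$ such that, for all $D\le\infty$,
$$\mu_D=J\,m_D/c_D,\qquad c_D=\int_{Z^\circ} J\,dm_D .$$
Indeed, up to scalars, $\mu_D$ and $m_D$ disintegrate locally over the same measure on absolute periods. The fiber measures are the flat area given by the relative period and the hyperbolic area on $G_2/K_2$. We let $J$ be their ratio.

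\item We have $\inf_Dc_D>0$. Indeed, the orbits $Z_D$ all meet a fixed compact set, by Proposition \ref{prop:main}(a) applied to constant functions. The group $L$ is a maximal connected subgroup and has finite index in its normalizer. So $m_D\to m_\infty$ by Dani-Margulis \cite{dm1993} and Mozes-Shah \cite{ms1995}. Hence $\liminf c_D\ge c_\infty>0$.

\item The representations $L^2_0(Z_D)$ of $L$ have a uniform spectral gap, by Selberg \cite{selberg1965} and Gelbart-Jacquet \cite{gj1978}. Let $\mathfrak b$ be the unit ball in the Lie algebra of $L$. Then there is a $C$, independent of $D$, such that every $F\in L^2(Z_D)$ with mean $\bar F$ satisfies
\begin{equation}
\label{eq:tau}
\int|F-\bar F|^2\,dm_D\le C\int_{\mathfrak b}\int|F(z\exp Y)-F(z)|^2\,dm_D(z)\,dY .
\end{equation}
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:genus2}]
Each single measure has a gap. So if the theorem fails, there are $D_n\to\infty$ and unit vectors $f_n\in L^2_0(\mu_{D_n})$ as in Proposition \ref{prop:main}. By part (a), we may assume that $\nu_n=|f_n|^2\mu_{D_n}$ converges to a $G$-invariant probability measure $\nu$. Put
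$$\sigma_n=m_{D_n}/c_{D_n},\qquad \sigma=\nu/J .$$
Then $\sigma_n$ is $L$-invariant, and $|f_n|^2\sigma_n\to\sigma$ against functions in $C_c(Z^\circ)$.

\medskip
\noindent\emph{Step 1: The $f_n$ are almost constant along paths.} Suppose $A\subset Z^\circ$ is compact and $A\exp(sY)\subset Z^\circ$ for $0\le s\le1$. We claim that
\begin{equation}
\label{eq:path}
\int_A|f_n(z\exp Y)-f_n(z)|^2\,d\sigma_n(z)\to0 .
\end{equation}
Cut the paths into a fixed number of short steps. Each step joins nearby points on one local branch of $E_{D_n}$. The measure $\sigma_n$ is $L$-invariant, and on a compact subset of $Z^\circ$ it is at most a fixed multiple of $\mu_{D_n}$. So, once we let the area vary in $[1,2]$, each step defines a bounded multiple of a coupling. The claim follows from Proposition \ref{prop:main}(b).

\medskip
\noindent\emph{Step 2: The measure $\sigma$ is finite and $L$-invariant.} By (\ref{eq:path}), the measure $\sigma$ is locally invariant under $L$ on $Z^\circ$. The preimage of a closed $G$-orbit meets each $G_2$-orbit in countably many $K_2$-cosets. By local invariance and Fubini's theorem, it is $\sigma$-null. There are only countably many closed orbits. Hence the classification gives $\nu=\sum_{D\le\infty}p_D\mu_D$, with $p_D\ge0$ and $\sum p_D=1$. By (iii),
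$$\sigma=\sum_{D\le\infty}p_D\,m_D/c_D .$$
This is an $L$-invariant measure on $Z$ carried by $Z^\circ$, and it is finite by (iv).

\medskip
\noindent\emph{Step 3: Cutting off.} Let $\chi\in C_c(Z^\circ)$ with $0\le\chi\le1$, and put $F_n=\chi f_n$. We claim that for each $Y\in\mathfrak b$, with $\ell=\exp Y$,
\begin{equation}
\label{eq:cutoff}
\lim_{n\to\infty}\int|F_n(z\ell)-F_n(z)|^2\,d\sigma_n=\int|\chi(z\ell)-\chi(z)|^2\,d\sigma .
\end{equation}
Expand the square. The two diagonal terms converge to $\int\chi^2d\sigma$. The cross term involves $u(z)=\chi(z)\chi(z\ell)$.

Let $N$ be the set of $z$ whose path $z\exp(sY)$, $0\le s\le 1$, leaves $Z^\circ$. This set is closed, and it is $\sigma$-null by (ii). Write $u=u_1+u_2$, with $u_1,u_2\ge0$ continuous, $u_1$ supported away from $N$, and $\int u_2\,d\sigma$ as small as we like. By (\ref{eq:path}), the integral $\int u_1(z)f_n(z\ell)\overline{f_n(z)}\,d\sigma_n$ converges to $\int u_1\,d\sigma$. By Cauchy-Schwarz and the invariance of $\sigma_n$ and $\sigma$, the corresponding integral with $u_2$ has absolute value at most $\int u_2\,d\sigma+o(1)$. This proves (\ref{eq:cutoff}).

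By (\ref{eq:tau}), (\ref{eq:cutoff}) and dominated convergence, the constants $a_n=\bar F_n$ satisfy
\begin{equation}
\label{eq:nearconst}
\limsup_{n\to\infty}\int|\chi f_n-a_n|^2\,d\sigma_n\le C\int_{\mathfrak b}\int|\chi(z\exp Y)-\chi(z)|^2\,d\sigma\,dY .
\end{equation}
Since $\sigma$ is finite and carried by $Z^\circ$, the right-hand side tends to zero as $\chi$ increases to the indicator function of $Z^\circ$.

\medskip
\noindent\emph{Step 4: Conclusion.} Let $\eta=1/100$. By Proposition \ref{prop:main}(a), applied to $f_n$ and to constants, there is a compact $K\subset\cH(1,1)$ with $\nu_n(K)\ge1-\eta$ and $\mu_{D_n}(K)\ge1-\eta$ for all $n$. The function $J$ is bounded over $K$. So by (\ref{eq:nearconst}) we can choose $\chi$, equal to $1$ over $K$, such that
$$\|f_n-a_n\|_{L^2(K,\mu_{D_n})}\le\eta\qquad\text{for large }n.$$
Since $f_n$ has mean zero, Cauchy-Schwarz on the complement of $K$ gives $|\int_Kf_n\,d\mu_{D_n}|\le\eta$. Hence $|a_n|\le3\eta$, and so $\nu_n(K)\le(4\eta)^2$. This is a contradiction.
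\end{proof}

\section{Proof of Proposition \ref{prop:main} (Regularity result)}
\label{sec:prop}

Throughout this section, $\cM_n$ and $f_n$ are as in the proposition. The hypothesis implies that $\|hf_n-f_n\|\to0$ uniformly for $h$ in any compact subset of $G$. We write $\lambda_n=\lambda_{\cM_n}$.

\subsection{Tightness}

We use the recurrence function of \cite{em2001,athreya2006}, in the form stated in \cite[Proposition 2.13]{emm2015} for the empty submanifold. There are an $SO(2)$-invariant function $\alpha:\cH\to[1,\infty)$ with relatively compact sublevel sets, and constants $T,b>0$ and $\beta>1$, such that for all $x\in\cH$,
$$\frac1{2\pi}\int_0^{2\pi}\alpha(g_Tr_\theta x)\,d\theta\le\frac{\alpha(x)}4+b,\qquad \beta^{-1}\alpha(x)\le\alpha(g_Tx)\le\beta\alpha(x).$$
Let $\kappa$ be the law of $r_\phi g_Tr_\theta$, where $\phi$ and $\theta$ are independent and uniform. It is invariant under $h\mapsto h^{-1}$. Below, the norm of a signed measure is its total variation.

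\begin{lem}
\label{lem:tight}
For every $\epsilon>0$ there are a compact $K\subset\cH$ and a $\delta>0$ with the following property. If $\nu$ is a probability measure on $\cH$, and $\|h\nu-\nu\|\le\delta$ for all $h$ in the support of $\kappa$, then $\nu(K)\ge1-\epsilon$.
\end{lem}

\begin{proof}
For $s\ge4b$, put
$$c(h,x)=\log\max(\alpha(hx),s)-\log\max(\alpha(x),s).$$
For $h$ in the support of $\kappa$ we have $|c(h,x)|\le\log\beta$. Also $c(h^{-1},x)=-c(h,h^{-1}x)$. Since $\kappa$ is symmetric, it follows that
$$\left|\iint c(h,x)\,d\kappa(h)\,d\nu(x)\right|\le\delta\log\beta .$$
If $\alpha(x)\le s/\beta$, then $c(h,x)=0$. If $\alpha(x)\ge\beta s$, then Jensen's inequality gives
$$\int c(h,x)\,d\kappa(h)\le\log\left(\frac14+\frac b{\alpha(x)}\right)\le-\log2 .$$
Therefore
$$(\log2)\,\nu\{\alpha\ge\beta s\}\le(\log\beta)\big(\nu\{s/\beta<\alpha<\beta s\}+\delta\big).$$
For $s=4b\beta^{2j}$ with $1\le j\le N$, the sets on the right are disjoint. So one of them has measure at most $1/N$, and we get
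$$\nu\{\alpha\ge4b\beta^{2N+1}\}\le(\log_2\beta)(1/N+\delta).$$
Take $N$ large and $\delta$ small.
\end{proof}

Since $\|h\nu_n-\nu_n\|\le2\|hf_n-f_n\|$, the lemma proves Proposition \ref{prop:main}(a).

\subsection{Conventions for part (b)}

We pull everything back to the level three cover of the stratum, which is a manifold. The pullback of $\cM_n$ may be disconnected, but we will not use connectedness. We also fix a non-principal ultrafilter on $\mathbb N$, and take all limits $\lim_n$ and $\lim_R$ along it. The radius $r$ that we find will not depend on the ultrafilter, so this is enough. We may assume that $d=\dim V$ is the same for all $\cM_n$. Put $\nu=\lim_n\nu_n$, a $G$-invariant probability measure.

A \emph{box} is a relatively compact open set $U\subset\widehat\cH$ that period coordinates map diffeomorphically onto a convex set. A \emph{sheet} of $\cM_n$ over $U$ is a component $S$ of the preimage of $U$ in $\widehat\cM_n$. The immersion is proper and locally linear. So $S$ maps bijectively onto $U\cap W_S$ for a subspace $W_S=V_S\otimes\R^2$, and only finitely many sheets meet any compact subset of $U$. We trivialize the flat bundle over each sheet.

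For $\chi\in C_c^\infty(U)$, we can thus regard $\chi f_n$ on $S$ as a Hilbert-valued function on $W_S$. We take its Fourier transform with respect to $\lambda_n$, normalized so that Plancherel's theorem holds. The sums $\sum_S\|\chi f_n\|^2_{L^2(S)}$ are bounded in $n$.

We need one fact about the Teichm\"uller flow. Write $\wedge$ for the intersection pairing, computed in absolute cohomology. The tangent space to $\widehat\cH$ at $x$ splits $g_t$-equivariantly as $E^u\oplus E^0\oplus E^s$, where
$$E^u=\{v\otimes e_1:v\wedge\im\omega=0\},\qquad E^s=\{v\otimes e_2:v\wedge\re\omega=0\},$$
and $E^0$ is spanned by $\re\omega\otimes e_1$ and $\im\omega\otimes e_2$. We use the continuous norm of \cite{agy2006}, for which $g_t$ changes lengths by a factor of at most $e^{2|t|}$. It is invariant under rescaling the surface.

\medskip
\noindent\textbf{(F)} \emph{For $\nu$-almost every $x$, the Lyapunov exponents of $g_t$ are positive on $E^u(x)$, zero on $E^0(x)$, and negative on $E^s(x)$.}
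\medskip

This follows from Forni's theorem \cite[Section 2]{forni2002} that the second Kontsevich-Zorich exponent of any ergodic $g_t$-invariant probability measure is less than $1$. The purely relative classes contribute only zero exponents to that cocycle. See also \cite[Section 4]{ag2013}.

\subsection{The measure of high frequencies}

Let $\mathcal P\to\widehat\cH$ be the bundle of triples $(x,V,\xi)$. Here $V\subset H^1(X,\Sigma;\R)$ is a subspace of dimension $d$, and $\xi$ is a nonzero linear form on $V\otimes\R^2$, up to positive scalars. The group $G$ acts on $\mathcal P$, by parallel transport on $V$ and linearly on $\R^2$. Over a box $U$, the bundle is a product $U\times\Xi$, where $\Xi$ is a compact manifold.

Fix a Euclidean norm in the coordinates of $U$. Fix a smooth nondecreasing function $\vartheta$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For real-valued $\chi,\chi'\in C_c^\infty(U)$ and $p\in C^\infty(\Xi)$, define
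$$B(\chi,\chi';p)=\lim_R\ \lim_n\ \sum_S\int_{W_S^*}\vartheta(|\xi|/R)\,p(V_S,\xi)\,\big\langle\widehat{\chi f_n}(\xi),\widehat{\chi'f_n}(\xi)\big\rangle\,d\xi .$$

\begin{lem}
\label{lem:measure}
There is a Radon measure $m$ on $\mathcal P$ such that $B(\chi,\chi';p)=\int\chi\chi'p\,dm$ in every box. It has the following properties.
\begin{enumerate}[(i)]
\item Its projection to $\widehat\cH$ is at most $\nu\otimes a^{d-1}da$.
\item It is $G$-invariant.
\item For $m$-almost every $(x,V,\xi)$, we have $x\in V\otimes\R^2$ and $\xi(x)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The multiplier $p_R(\xi)=\vartheta(|\xi|/R)\,p(V_S,\xi)$ has Lipschitz constant $O(1/R)$, uniformly in $S$. On the Fourier side, its commutator with multiplication by $\chi'$ has kernel
$$(p_R(\xi)-p_R(\xi'))\,\widehat{\chi'}(\xi-\xi').$$
The restrictions of $\chi'$ to the subspaces $W_S$ have uniformly bounded derivatives. So by Young's inequality the commutator has norm $O(1/R)$, uniformly in $S$. It follows that
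$$B(\chi,\chi';p)=B(\chi\chi',\chi_0;p)$$
for any $\chi_0\in C_c^\infty(U)$ that equals $1$ near the supports of $\chi$ and $\chi'$. In particular, $B$ depends only on $\chi\chi'$ and $p$. We obtain a bilinear form in these two variables.

This form is nonnegative when $\chi=\chi'$ and $p\ge0$. Every nonnegative $\psi\in C_c^\infty(U)$ is a limit of the smooth squares $\psi+\epsilon\chi_0^2$, where $\chi_0=1$ near the support of $\psi$. So the form is nonnegative on all pairs of nonnegative functions. It is therefore given by a Radon measure on $U\times\Xi$. Plancherel's theorem gives (i).

Next we check that the choice of Euclidean norm does not matter. The quantity
$$\lim_n\sum_S\int_{|\xi|>R}|\widehat{\chi f_n}|^2\,d\xi$$
is bounded and monotone in $R$. Hence the contribution of a shell $R/C\le|\xi|\le CR$ tends to zero as $R\to\infty$, and changing the norm affects only such a shell. Changes of period coordinates are linear, and changes of trivialization are constant unitary maps. So the measures from different boxes agree, and they define $m$.

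An element $h\in G$ is also linear in coordinates, and it preserves $\lambda_n$. So the measure attached to the sequence $hf_n$ is $hm$. Since $\|hf_n-f_n\|\to0$, it is also $m$. This proves (ii).

The condition $x\in V\otimes\R^2$ is closed and holds on every sheet, so it holds on the support of $m$. Finally, let $x_j$ be orthonormal coordinates on $U$, and identify $W_S^*$ with $W_S$. Then
$$\int\chi^2\,\frac{\xi(x)^2}{|\xi|^2}\,dm=\sum_{j,k}B\Big(x_j\chi,x_k\chi;\frac{\xi_j\xi_k}{|\xi|^2}\Big)
=\lim_R\lim_n\sum_S\int\frac{\vartheta(|\xi|/R)}{|\xi|^2}\Big|\sum_j\xi_j\,\widehat{x_j\chi f_n}\Big|^2d\xi .$$
Up to a constant, the inner sum is the Fourier transform of the divergence on $W_S$ of $x\,\chi f_n$. Since $f_n$ is constant along rays, this divergence equals $(2d\chi+x\cdot\nabla\chi)f_n$, which is bounded in $L^2$. So the expression inside the limits is $O(R^{-2})$. This proves (iii).
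\end{proof}

\begin{lem}
\label{lem:zero}
The measure $m$ is zero.
\end{lem}

\begin{proof}
Restrict $m$ to surfaces whose area lies in a compact interval. By Lemma \ref{lem:measure}, we get a finite $G$-invariant measure, and (F) holds at almost every base point.

Let $(x,V,\xi)$ be a typical point. The space $W=V\otimes\R^2$ contains $x$, and hence $E^0(x)$. So it splits as $W^u\oplus E^0\oplus W^s$, where $W^u=W\cap E^u$ and $W^s=W\cap E^s$. Let $\xi^u,\xi^0,\xi^s$ be the restrictions of $\xi$ to the three summands.

The flow sends $\xi$ to $\xi\circ g_{-t}$. If $\xi^s\ne0$, then by (F) the ratio $(\|\xi^u\|+\|\xi^0\|)/\|\xi^s\|$ tends to zero along the forward orbit. By Poincar\'e recurrence, the ratio was zero to begin with. The same argument applies to $\xi^u$ in backward time. So almost every point satisfies one of three conditions:
\begin{enumerate}[(1)]
\item $\xi$ vanishes on $W^u\oplus E^0$, and hence on $V\otimes e_1$;
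\item $\xi$ vanishes on $W^s\oplus E^0$, and hence on $V\otimes e_2$;
\item $\xi$ vanishes on $W^u\oplus W^s$.
\end{enumerate}

The measure is also invariant under rotations. So for almost every point, one of the three conditions holds at $r_\theta(x,V,\xi)$ for infinitely many $\theta\in[0,\pi)$. In cases (1) and (2), the form $\xi$ then vanishes on $V\otimes e$ for two independent vectors $e\in\R^2$. Thus $\xi=0$.

Consider case (3). Let $V_0$ be the set of $v\in V$ with $v\wedge\re\omega=v\wedge\im\omega=0$. Then
$$W=(V_0\otimes\R^2)\oplus\mathfrak{sl}_2(\R)\,x\oplus\R x .$$
The space $W^u$ contains $V_0\otimes e_1$. It also contains $Nx=\im\omega\otimes e_1$, where $N=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. So $\xi$ vanishes on $V_0\otimes r_\theta^{-1}e_1$ and on $r_\theta^{-1}Nr_\theta x$, for infinitely many $\theta$. These span the first two summands of $W$. Also $\xi(x)=0$ by Lemma \ref{lem:measure}(iii). Again $\xi=0$.

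Since $\xi\ne0$ at every point of $\mathcal P$, we conclude that $m=0$.
\end{proof}

The absence of high frequencies gives a modulus of continuity that is uniform in $n$.

\begin{lem}
\label{lem:cont}
For every compact $K\subset\widehat\cH$, we have $\lim_{r\to0}\lim_n e(f_n;K,r)=0$.
\end{lem}

\begin{proof}
By a finite covering, we may assume that $K$ lies in a box $U$. Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $K$. On each sheet, write $\chi f_n=f'+f''$, where $f''$ is obtained by applying the multiplier $\vartheta(|\xi|/R)$.

Let $\epsilon>0$. By Lemma \ref{lem:zero}, we can fix $R$ so that $\lim_n\sum_S\|f''\|^2<\epsilon$. Both marginals of a coupling are at most $\lambda_n$. So the contribution of $f''$ to any coupling is at most $4\sum_S\|f''\|^2$.

The function $f'$ is the convolution of $\chi f_n$ with $R^{2d}k(R\,\cdot)$, for a fixed Schwartz function $k$. Put $k^*(y)=\sup_{|y'|\le1}|\nabla k(y+y')|$, which is integrable. For $\eta\le1/R$,
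$$\sup_{|w|\le\eta}|f'(x+w)-f'(x)|\le\eta R\,\big(|\chi f_n|*R^{2d}k^*(R\,\cdot)\big)(x).$$
By Young's inequality, the contribution of $f'$ to a coupling of size $r$ is $O(r^2R^2)$. Now let $r\to0$, and then $\epsilon\to0$.
\end{proof}

\subsection{The Hopf argument}

\begin{proof}[Proof of Proposition \ref{prop:main}(b)]
We first smooth $f_n$ along orbits. Replace it by its convolution with a fixed smooth, compactly supported probability density $\varphi$ on $G$. This changes $f_n$ by $o(1)$ in $L^2$. So it affects neither $\nu$, nor Lemma \ref{lem:cont}, nor the statement to be proved.

For $h$ in a compact set, the new difference $f_n(hx)-f_n(x)$ is an integral of the old differences $f_n(h'x)-f_n(x)$. The kernel is a difference of two translates of $\varphi$, so it is bounded and supported in a compact set. Recall also that $f_n$ is constant along rays. Hence for every compact $Q'\subset GL_2^+(\R)$,
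\begin{equation}
\label{eq:sup}
\int\sup_{h\in Q'}|f_n(hx)-f_n(x)|^2\,d\mu_{\cM_n}(x)\to0 .
\end{equation}

Let $U$ be a box and let $A\subset U$ be compact. For $x\in A$ and a small $v\in H^1(X,\Sigma;\R)$, put
$$y=x+v\otimes e_2,\qquad z=\operatorname{diag}\big(1,\operatorname{area}(x)/\operatorname{area}(y)\big)\,y .$$
The map $x\mapsto z$ is $C^1$-close to the identity, and it preserves $V\otimes\R^2$ whenever $v\in V$. So there is an $r_0>0$, depending only on $A$ and $U$, with the following property. If $v\in V_S$ and $|v|\le r_0$, then $y,z\in U$, and $x\mapsto z$ is injective on $S\cap A$ with Jacobian at least $1/2$.

The surfaces $x$ and $z$ have the same real part and the same area. Therefore
$$z-x\in E^s(x)=E^s(z).$$

For each $n$ and each sheet $S$, choose any $v_S\in V_S$ with $|v_S|\le r_0$, and use it to define $y$ and $z$ on $S$. We claim that
\begin{equation}
\label{eq:stable}
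\lim_n\sum_S\int_{S\cap A}|f_n(z)-f_n(x)|^2\,d\lambda_n(x)=0 .
\end{equation}

Let $\epsilon>0$. Choose a compact $K_1\subset\cH$ whose interior has $\nu$-measure greater than $1-\epsilon$. Let $K_2\subset\widehat\cH$ consist of the rescalings of $K_1$ whose areas occur in $\overline U$. By Lemma \ref{lem:cont}, there is an $r_1>0$ with $\lim_ne(f_n;K_2,r_1)<\epsilon$.

For $\eta,t>0$, let $O\subset\cH$ be the set of $x$ such that $g_tx$ lies in the interior of $K_1$ and $g_t$ has norm less than $\eta$ on $E^s(x)$. This set is open. Call a point of $U$ \emph{good} if its unit-area rescaling lies in $O$. Choose $\eta$ so small that $g_t(z-x)$ has norm at most $r_1$ whenever $x$ or $z$ is good; here the norm is taken at the image of the good point. By (F), we can then fix $t$ so that $\nu(O)>1-2\epsilon$. Thus $\lim_n\nu_n(\cH\setminus O)\le2\epsilon$.

Consider first the pairs in which neither $x$ nor $z$ is good. By the Jacobian bound, their contribution to (\ref{eq:stable}) is at most a constant times $\nu_n(\cH\setminus O)$. The constant depends only on $U$.

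For the other pairs, we write
$$|f_n(z)-f_n(x)|\le|f_n(z)-f_n(g_tz)|+|f_n(g_tz)-f_n(g_tx)|+|f_n(g_tx)-f_n(x)| .$$
The parallel transports here are compatible, since the segment from $x$ to $z$ sweeps out a homotopy under the flow. As $t$ is fixed, the first and third terms tend to zero in $L^2$. The flow preserves $\lambda_n$. So the pairs $(g_tx,g_tz)$ with $x$ good define at most twice a coupling of size $r_1$ over $K_2$. So do the pairs $(g_tz,g_tx)$ with $z$ good. The middle term therefore contributes $O(\epsilon)$. Since $\epsilon$ was arbitrary, (\ref{eq:stable}) follows.

By (\ref{eq:sup}), we may replace $z$ by $y$ in (\ref{eq:stable}). The same argument with $g_{-t}$ handles translations by $v\otimes e_1$. Every $w\in W_S$ is a sum of one translation of each kind, and the $v_S$ were arbitrary. Applying the two estimates on a slightly larger compact set, we find an $r>0$, depending only on $A$ and $U$, such that
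$$\lim_n\sum_S\ \sup_{w\in W_S,\ |w|\le2r}\ \int_{S\cap A}|f_n(x+w)-f_n(x)|^2\,d\lambda_n(x)=0 .$$
Let $\Delta_n(x)$ be the average of $|f_n(x+w)-f_n(x)|^2$ over the ball $|w|\le2r$ in $W_S$. Then $\lim_n\int_A\Delta_n\,d\lambda_n=0$.

Finally, let $x$ and $x'$ be points of $S\cap A$ at distance at most $r$. Compare both values of $f_n$ with its values on the ball of radius $r$ about $x$. This gives
$$|f_n(x)-f_n(x')|^2\le2\cdot4^d\,\big(\Delta_n(x)+\Delta_n(x')\big).$$
Integrate against a coupling, and cover $K$ by the interiors of finitely many such sets $A$. After decreasing $r$, we obtain $\lim_ne(f_n;K,r)=0$.
\end{proof}

\section{Open questions on spectral gaps}
\label{sec:questions}

\begin{question}
Does Theorem \ref{thm:genus2} also hold for the closed orbits?
\end{question}

For square-tiled surfaces in $\cH(2)$, this is McMullen's conjecture that the graphs of the $SL_2(\Z)$-orbits form an expander family (see \cite{jm2023}). Proposition \ref{prop:main} says nothing new about a closed orbit, because every tangent direction to such an orbit is already a direction of the action.

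\begin{question}
In a stratum of genus at least three, do the affine invariant submanifolds that are not closed orbits have a uniform spectral gap?
\end{question}

By Eskin-Filip-Wright \cite{efw2018}, all but finitely many of them have rank one. Proposition \ref{prop:main} applies to these. What is missing is a replacement for (\ref{eq:tau}), for instance for Hurwitz spaces of branched covers of tori.

\begin{question}
Is there a constant $c>0$, depending only on $\cM$, such that $\gap(\pi_\rho)\ge c\,\gap(\rho)$ for every $\rho$?
\end{question}

Theorem \ref{thm:transfer} bounds $\gap(\pi_\rho)$ from below by some positive function of $\gap(\rho)$, but our proof does not identify that function.

\end{document}
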